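# The box dimension of a planar self-affine set need not exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give six explicit invertible affine contractions of the plane whose attractor has lower box dimension at most 5/4 and upper box dimension at least 4/3. For every finite r we also construct a repeller of a $C^r$ expanding map of the 2-torus, and a $C^r$ horseshoe in dimension three, whose box dimensions do not exist. This answers questions of Jurga and Banaji in the lowest possible ambient dimensions. In the other direction, we prove that the box dimension of a planar self-affine set exists if the system is strongly separated, or if it is strongly irreducible with arbitrary overlaps.

## 1. Introduction

Let $N_\delta(E)$ be the least number of sets of diameter at most $\delta$ that cover $E$. The lower and upper box dimensions $\underline{\dim}_B E$ and $\overline{\dim}_B E$ are the lower and upper limits of $\log N_\delta(E)/\log(1/\delta)$ as $\delta\to0$. The box dimension *exists* if they agree.

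A *self-affine set* is the attractor $F=\bigcup_i S_i(F)$ of finitely many invertible affine contractions of $\mathbb R^d$. It is *strongly separated* if the union is disjoint. A *repeller* of an expanding map $f$ is a compact set $\Lambda=f(\Lambda)$ such that $\Lambda=\{x: f^n(x)\in O\text{ for all }n\ge0\}$ for some open set $O$. A *basic set* of a diffeomorphism is a compact, transitive, locally maximal hyperbolic set.

### Previous results

The box dimension exists for self-similar sets [F89], for conformal repellers [Bar, GP] and for surface horseshoes [PV]. It was a folklore conjecture that it exists for every self-affine set. It does for almost all translations under a norm condition [F88], and for separated box-like sets [Fr]. It also does for strongly irreducible planar systems with the strong open set condition [BHR] or exponential separation [HR]. See [BKK] for further positive results, and [LPTX] for generic surface repellers.

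Jurga [J] found a compact invariant set of an expanding toral endomorphism whose box dimension does not exist. She asked whether this can happen for self-affine sets, for repellers and for basic sets [J, Questions 1.3, 5.1, 5.2]. Examples were later found among infinitely generated self-conformal sets [BR] and attractors of bi-Lipschitz systems [BBFLX].

Very recently Banaji [Ban] disproved the folklore conjecture in $\mathbb R^3$. By lifting, he obtained a strongly separated example, and hence a repeller, in $\mathbb R^4$. Three dimensions are essential to his construction. He asks whether the conjecture holds in the plane, and whether it holds under strong separation in $\mathbb R^3$ [Ban, Open Questions 1.4, 1.5]. He also raises the separated planar case.

### New results

**Theorem A.** Let $\tau\in(0,1)$ be a Liouville number, for example $\sum_{l\ge1}2^{-l!}$. The attractor $F\subset\mathbb R^2$ of the six maps

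$$(x,y)\mapsto\Big(\frac x4,\ \frac{x+y+t}{2}\Big),\quad t\in\{0,1,\tau,1+\tau\},\qquad (x,y)\mapsto\Big(\frac{x+j}2,\ \frac{y}{2^{16}}\Big),\quad j\in\{0,1\},$$

satisfies

$$\underline{\dim}_B F\le \frac54<\frac43\le\overline{\dim}_B F .$$

Moreover, for every $\varepsilon>0$ there is a planar self-affine set with lower box dimension less than $1+\varepsilon$ and upper box dimension greater than $3/2-\varepsilon$.

**Theorem B.** Each of the following classes contains a set whose box dimension does not exist. Here $r$ is any positive integer.

1. Strongly separated self-affine sets in $\mathbb R^3$.
2. Repellers of $C^r$ expanding maps of $\mathbb T^2$.
3. Repellers of $C^\infty$ expanding maps of $\mathbb T^3$.
4. Basic sets of $C^r$ diffeomorphisms of any given 3-manifold.
5. Basic sets of $C^\infty$ diffeomorphisms of any given 4-manifold.

In (2)–(5) the dynamics on the set is conjugate to a full shift. In (4) and (5) the intersections of the set with its local stable manifolds also have no box dimension.

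A planar system is *strongly irreducible* if its linear parts preserve no nonempty finite set of lines.

**Theorem C.** Let $F$ be a planar self-affine set.

(a) If the system is strongly irreducible, then $\dim_H F=\underline{\dim}_B F=\overline{\dim}_B F$. No separation is assumed.

(b) If $F$ is strongly separated, then its box dimension exists. Nothing is assumed about the linear parts.

Self-affine subsets of the line are self-similar, and counterexamples embed in higher dimensions. So the folklore conjecture is now decided in every dimension.

**Corollary.** Every self-affine set in $\mathbb R^d$ has a box dimension if and only if $d=1$. Every strongly separated self-affine set in $\mathbb R^d$ has a box dimension if and only if $d\le2$.

### Method

As in [Ban], a Liouville translation makes the system in Theorem A look separated at some scales and heavily overlapping at others. The new ingredient is a shear, combined with two families of maps that contract most strongly in different directions.

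The last two maps put a horizontal segment in $F$. The first four turn it into $4^n$ steep parallel segments. Steepness makes these much closer together than their vertical spacing, so when they are evenly spread they fill a thin column. If $\tau$ is rational, however, a lattice constraint bounds the number of translates of each cylinder by a constant times the reciprocal of its length.

The surface repeller uses a different mechanism, since it cannot have overlaps. Theorem C is deduced from results of [BHR] and [HR] by extracting suitable subsystems.

Throughout, $C$ denotes a constant independent of the scale, which may change from line to line. For a word $w=w_1\cdots w_n$ we write $S_w=S_{w_1}\circ\cdots\circ S_{w_n}$, and $A_w$ for the linear part of $S_w$ when it is affine.

## 2. Proof of Theorem A

Fix integers $p,q\ge2$ and a vector $\boldsymbol\tau\in[0,1]^p$. Let $F_{\boldsymbol\tau}$ be the attractor of

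$$U_e(x,y)=\Big(2^{-p}x,\ \frac{x+y+e\cdot\boldsymbol\tau}{2}\Big),\quad e\in\{0,1\}^p,\qquad V_j(x,y)=\Big(\frac{x+j}2,\ 2^{-q}y\Big),\quad j\in\{0,1\}.$$

The linear parts are invertible and have norm at most $3/4$. All the maps send $D=[0,1]\times[0,p+1]$ into itself, so $F_{\boldsymbol\tau}\subset D$. The six maps in Theorem A are the case $p=2$, $q=16$, $\boldsymbol\tau=(1,\tau)$.

### Scales with many boxes

**Lemma 2.1.** Suppose there is $\eta\in(0,1]$ such that, for infinitely many $n$,

$$|k\cdot\boldsymbol\tau|\ge\eta\,2^{-(p-1)n}\quad\text{for all }k\in\mathbb Z^p\text{ with }0<\|k\|_\infty<2^n. \tag{1}$$

Then $\overline{\dim}_B F_{\boldsymbol\tau}\ge(3p-2)/(2p-1)$.

*Proof.* The attractor of $\{V_0,V_1\}$ is $[0,1]\times\{0\}$, so this segment lies in $F_{\boldsymbol\tau}$. We have

$$U_{e_1}\circ\cdots\circ U_{e_n}(x,0)=\big(2^{-pn}x,\ \beta_nx+2^{-n}k\cdot\boldsymbol\tau\big),$$

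where

$$k=\sum_{j=1}^n2^{n-j}e_j,\qquad \beta_n=\sum_{j=1}^n2^{-j}2^{-p(n-j)}\in[2^{-n},2^{1-n}].$$

The vector $k$ ranges over $\{0,\dots,2^n-1\}^p$. Thus $F_{\boldsymbol\tau}$ contains $2^{pn}$ parallel segments of length at least $2^{-n}$ and slope $\sigma\le2\cdot2^{(p-1)n}$.

If (1) holds, their intercepts differ by at least $\eta2^{-pn}$. The distance between any two segments is then at least

$$\frac{\eta2^{-pn}}{\sqrt{1+\sigma^2}}>\delta:=\frac\eta4\,2^{-(2p-1)n}.$$

Hence $N_\delta(F_{\boldsymbol\tau})\ge2^{pn}\,2^{-n}/\delta\ge2^{(3p-2)n}$. ∎

### Scales with few boxes

A *pattern* is a word in the three letters $U,V_0,V_1$. The pattern of a composition of our maps is obtained by forgetting the subscripts $e$. Put

$$a_U=2^{-p},\quad c_U=\tfrac12,\qquad a_{V_j}=\tfrac12,\quad c_{V_j}=2^{-q},$$

and extend $a$ and $c$ multiplicatively to patterns. Define $\kappa=\kappa(q)>0$ by

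$$2^{-\kappa}+2\cdot2^{-q\kappa}=1 .$$

Then $\kappa(q)\to0$ as $q\to\infty$. Also $\kappa(16)<1/4$, since $2^{-1/4}+2^{-3}<1$.

For $0<\delta<1/2$, let $\mathcal P_\delta$ be the set of patterns $w=w_1\cdots w_n$ with $c_w\le\delta<c_{w_1\cdots w_{n-1}}$. They satisfy $c_w>2^{-q}\delta$ and $n\le1+\log_2(1/\delta)$. Every infinite pattern has exactly one prefix in $\mathcal P_\delta$, so $\sum_{w\in\mathcal P_\delta}c_w^\kappa=1$. Therefore

$$\#\mathcal P_\delta\le C\delta^{-\kappa}. \tag{2}$$

**Lemma 2.2.** Let $Q$ be a positive integer and $\boldsymbol\tau\in[0,1]^p\cap Q^{-1}\mathbb Z^p$. For $0<\delta<1/2$,

$$N_\delta(F_{\boldsymbol\tau})\le C\,Q\,\delta^{-1-\kappa}\log(1/\delta),$$

where $C$ depends only on $p$ and $q$.

*Proof.* Fix $w=w_1\cdots w_n\in\mathcal P_\delta$ and put

$$\ell_j=c_{w_1\cdots w_j}\,a_{w_{j+1}\cdots w_n}\qquad(0\le j\le n).$$

Every composition with pattern $w$ has the form

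$$S(x,y)=(a_wx+x_w,\ b_wx+c_wy+y_w+t).$$

Here $x_w$ and $y_w$ depend only on $w$, the coefficients are

$$a_w=\ell_0,\qquad c_w=\ell_n,\qquad b_w=\sum_{j:\,w_j=U}\ell_j,$$

and $t$ belongs to

$$T_w=\Big\{\sum_{i:\,w_i=U}c_{w_1\cdots w_i}\,(e_i\cdot\boldsymbol\tau)\ :\ e_i\in\{0,1\}^p\Big\}.$$

We claim that

$$\#T_w\le(p+1)\,Q/\ell_j\qquad\text{for every }0\le j\le n. \tag{3}$$

Split the sum defining $t$ after the index $j$. All ratios are reciprocals of integers, so the part with $i\le j$ lies in $[0,p]\cap Q^{-1}c_{w_1\cdots w_j}\mathbb Z$. It therefore takes at most $(p+1)Q/c_{w_1\cdots w_j}$ values. In the part with $i>j$, each letter $U$ offers $2^p=1/a_U$ choices. So this part takes at most $1/a_{w_{j+1}\cdots w_n}$ values. This proves (3).

The set $S(D)$ lies within distance $(p+1)c_w$ of a segment of length at most $a_w+b_w$. Since $2^{-q}\delta<c_w\le\delta$,

$$N_\delta(S(D))\le C\,\frac{a_w+b_w+c_w}{\delta}\le\frac C\delta\sum_{j=0}^n\ell_j .$$

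By (3), all the sets $S(D)$ with pattern $w$ together can be covered by

$$\frac C\delta\sum_{j=0}^n\ell_j\,\#T_w\le \frac{CQ(n+1)}{\delta}$$

sets of diameter $\delta$. Sum over $w\in\mathcal P_\delta$ and use (2). ∎

Points of $F_{\boldsymbol\tau}$ and $F_{\boldsymbol\tau'}$ with the same coding have the same first coordinate. Their second coordinates differ by at most $\sum_{i\ge1}2^{-i}\|\boldsymbol\tau-\boldsymbol\tau'\|_1=\|\boldsymbol\tau-\boldsymbol\tau'\|_1$. Lemma 2.2 therefore gives the following.

**Lemma 2.3.** Suppose $\delta_l\to0$, and that $\boldsymbol\tau^{(l)}\in[0,1]^p\cap Q_l^{-1}\mathbb Z^p$ satisfy $\|\boldsymbol\tau-\boldsymbol\tau^{(l)}\|_1\le C\delta_l$ and $\log Q_l=o(\log(1/\delta_l))$. Then $\underline{\dim}_BF_{\boldsymbol\tau}\le1+\kappa$.

### Choice of parameters

Take $p=2$, $q=16$ and $\boldsymbol\tau=(1,\tau)$ with $\tau$ Liouville. Lemma 2.3 applies by the definition of a Liouville number, and gives $\underline{\dim}_BF\le5/4$.

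If $Q$ is the denominator of a continued fraction convergent of $\tau$, then $\operatorname{dist}(j\tau,\mathbb Z)\ge1/(2Q)$ for $0<|j|<Q$. So (1) holds with $\eta=1/4$ whenever $2^n\le Q<2^{n+1}$. Lemma 2.1 gives $\overline{\dim}_BF\ge4/3$.

For the last assertion of Theorem A, take

$$\tau_1=1,\qquad \tau_i=\sum_{m\ge1}2^{-(i-1)m!}\quad(2\le i\le p).$$

Let $\boldsymbol\tau^{(l)}$ be obtained by truncating these series at $m=l$. Lemma 2.3 applies with $Q_l=2^{(p-1)l!}$ and $\delta_l=2^{-(l+1)!}$.

To check (1), put $n=l!$, so that $\tau_i^{(l)}$ is an odd multiple of $2^{-(i-1)n}$. Let $0<\|k\|_\infty<2^n$, and let $i$ be the largest index with $k_i\ne0$. The term $k_i\tau_i^{(l)}$ is not in $2^{-(i-2)n}\mathbb Z$, but all earlier terms of $k\cdot\boldsymbol\tau^{(l)}$ are. So $k\cdot\boldsymbol\tau^{(l)}$ is a nonzero multiple of $2^{-(p-1)n}$. It differs from $k\cdot\boldsymbol\tau$ by at most $2p\,2^{-ln}$. Thus (1) holds with $\eta=1/2$ for large $l$, and

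$$\underline{\dim}_BF_{\boldsymbol\tau}\le1+\kappa(q),\qquad\overline{\dim}_BF_{\boldsymbol\tau}\ge\frac{3p-2}{2p-1}.$$

Taking $p$ and $q$ large completes the proof of Theorem A. ∎

## 3. A separated $C^r$ example in the plane

By Theorem C(b), a strongly separated planar example cannot be affine. We keep the two families of maps, separate them horizontally, and replace the linear shear by a lacunary one.

Fix $r\ge1$ and put

$$m=6(r+1),\qquad L=2m+5,\qquad\lambda=L^{-(r+1)}.$$

For $1\le i\le m+2$ let $g_i(x)=(x+2i-1)/L$ and $J_i=g_i([0,1])$. The attractor $K$ of the $g_i$ is a Cantor set of box dimension $\log(m+2)/\log L$. Each $x\in K$ has a unique coding $i_1i_2\cdots$.

Choose a smooth 1-periodic function $\theta:\mathbb R\to[0,1]$ with $|\theta'|\le2L$, equal to 1 on $J_{m+2}$ and to 0 on the other $J_i$. Define

$$E=\mathbb N\cap\bigcup_{l\ge1}\big((2l)!,\,(2l+1)!\big],\qquad\psi(x)=\sum_{k\in E}\lambda^k\,\theta(L^{k-1}x).$$

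The $k$-th term has $C^r$ norm $O(L^{-k})$, so $\psi$ is $C^r$. Also $0\le\psi\le1$ and $|\psi'|\le1$. For $x\in K$, the value $\psi(x)$ is the sum of $\lambda^k$ over those $k\in E$ with $i_k=m+2$.

Let $\Lambda$ be the attractor of the contractions

$$S_i(x,y)=\begin{cases}\big(g_i(x),\ \tfrac12(y+\psi(x))\big),&1\le i\le m,\\[2pt] \big(g_i(x),\ 2^{-q}y\big),&i=m+1,\ m+2.\end{cases}$$

**Proposition 3.1.** If $q$ is large, then $\underline{\dim}_B\Lambda<\overline{\dim}_B\Lambda$.

*Proof.* Put $c_i=1/2$ for $i\le m$ and $c_i=2^{-q}$ otherwise. Then $\Lambda$ is the graph of the function $Y:K\to[0,1]$ given by

$$Y(x)=\sum_{j:\ i_j\le m}c_{i_1}\cdots c_{i_j}\,\psi(L^jx). \tag{4}$$

Define the pattern of a coding by replacing each $i\le m$ by $U$, and $m+1,m+2$ by $V_0,V_1$. In both estimates below, $k=(2l+1)!$ and $l\to\infty$.

*Few boxes.* Let $\delta=\lambda^{(2l+2)k}$. The set $E$ misses $(k,(2l+2)k]$, so the first $k$ letters of the pattern of $x$ determine $\psi(x)$ to within $\delta$.

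Suppose the patterns of $x$ and $x'$ begin with the same $w\in\mathcal P_\delta$ and agree for $k$ further letters. In (4), the terms with $j\le|w|$ differ by at most $\delta$ in total, and so do the remaining terms. By (2),

$$N_{2\delta}(Y(K))\le C\,3^k\delta^{-\kappa}=\delta^{-\kappa-o(1)}.$$

Since $\Lambda\subset K\times Y(K)$,

$$\underline{\dim}_B\Lambda\le\frac{\log(m+2)}{\log L}+\kappa(q). \tag{5}$$

*Many boxes.* Let $n=2(r+1)k$, so that $\lambda^k=L^{-n/2}$. Take any $u\in\{1,\dots,m\}^n$ and any $P\subset E\cap[1,k]$. Let $v\in\{m+1,m+2\}^k$ have $v_i=m+2$ exactly when $i\in P$. Let $x$ have coding $uv111\cdots$. By (4),

$$Y(x)=\sum_{i\in P}\omega_i,\qquad\omega_i=2^{-n}\lambda^i\sum_{h=0}^{n-1}(2\lambda)^h\,\mathbf 1_E(i+h).$$

For $i\in E$ we have $2^{-n}\lambda^i\le\omega_i\le2\cdot2^{-n}\lambda^i$. Considering the first index at which two sets $P$ differ, we see that their values of $Y$ differ by at least

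$$\tfrac12\,2^{-n}\lambda^k=\tfrac12(2\sqrt L)^{-n}\ge L^{-n}.$$

Different words $u$ give values of $x$ at least $L^{-n}$ apart. So $\Lambda$ contains $m^n2^{\#(E\cap[1,k])}$ points that are $L^{-n}$-separated. Since $\#(E\cap[1,k])/k\to1$,

$$\overline{\dim}_B\Lambda\ge\frac1{\log L}\Big(\log m+\frac{\log2}{2(r+1)}\Big). \tag{6}$$

Finally,

$$\log(m+2)-\log m\le\frac1{3(r+1)}<\frac{\log 2}{2(r+1)}.$$

So the bound in (6) exceeds the bound in (5) once $\kappa(q)$ is small. ∎

## 4. Proof of Theorem B

For (1) we use the standard lift, as in [Ban]. Number the maps of Theorem A as $S_1,\dots,S_6$, put $L=6^{13}$, and let

$$\widetilde S_i(z,x,y)=\big((z+2i-1)/L,\ S_i(x,y)\big).$$

The attractor $\widetilde F$ is strongly separated and projects onto $F$. It lies in the product of $F$ with a self-similar set of dimension $1/13$. Hence

$$\underline{\dim}_B\widetilde F\le\frac54+\frac1{13}<\frac43\le\overline{\dim}_B\widetilde F.$$

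Both this system and the system of Section 3 satisfy the hypotheses of the next lemma.

**Lemma 4.1.** Let $1\le r\le\infty$, and let $M\ge2$ and $L>2M$ be integers. Let $S_1,\dots,S_M$ be $C^r$ contractions of $\mathbb R^d$ of the form

$$(S_ix)_1=\frac{x_1+2i-1}L,\qquad(S_ix)_k=c_{ik}x_k+\varphi_{ik}(x_1,\dots,x_{k-1})\quad(k\ge2),$$

with $0<c_{ik}\le1/2$. Let $\Lambda$ be their attractor and $K$ its projection to the first coordinate.

(a) An affine copy of $\Lambda$ is a repeller of a $C^r$ expanding map of $\mathbb T^d$.

(b) $\Lambda\times K$ is a basic set of a compactly supported $C^r$ diffeomorphism of $\mathbb R^{d+1}$, with local stable manifolds contained in the hyperplanes $\mathbb R^d\times\{t\}$.

In both cases the dynamics is conjugate to a full shift.

*Proof.* Choose $R_2,\dots,R_d$ successively so large that every $S_i$ maps $B=[0,1]\times\prod_k[-R_k,R_k]$ into its interior. Rescaling the coordinates, we may assume that $R_k=1/4$. Put $J_i=[(2i-1)/L,\,2i/L]$. For $k\ge2$, the $k$-th coordinate of $S_i^{-1}x$ has the form $c_{ik}^{-1}x_k+\gamma_{ik}(x_1,\dots,x_{k-1})$.

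(a) Fix an integer $N\ge\max c_{ik}^{-1}$. Fix a smooth 1-periodic function $\chi$ with $\chi'\le1$ and $\chi(y)=y$ for $|y|\le1/4$. Using cutoffs, choose

- smooth functions $s_k:\mathbb T\to[2,N]$ equal to $c_{ik}^{-1}$ on $J_i$;
- $C^r$ functions $\gamma_k:\mathbb T^{k-1}\to\mathbb R$ equal to $\gamma_{ik}$ on $J_i\times[-\frac14,\frac14]^{k-2}$.

Define $f:\mathbb T^d\to\mathbb T^d$ by

$$f(x)_1=Lx_1,\qquad f(x)_k=Nx_k-(N-s_k(x_1))\chi(x_k)+\gamma_k(x_1,\dots,x_{k-1}).$$

The derivative $Df$ is bounded and lower triangular, with diagonal entries at least 2. So $f$ is expanding in the flat metric $\sum_k\varepsilon^{2k}dx_k^2$ for small $\varepsilon$.

The interior of $B$ embeds in $\mathbb T^d$, and $f=S_i^{-1}$ on $S_i(\operatorname{int}B)$. Hence the points whose orbits stay in $O=\bigcup_iS_i(\operatorname{int}B)$ are exactly the points of $\Lambda$. On their codings $f$ acts as the shift.

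(b) Define $G(x,t)=(S_ix,\ Lt-2i+1)$ near $B\times J_i$. These boxes are disjoint, and so are their images. Thus $G$ is an orientation-preserving $C^r$ embedding of a disjoint union of slightly larger closed discs. By the disc theorem [Pa], applied to one disc at a time, it extends to a compactly supported $C^r$ diffeomorphism of $\mathbb R^{d+1}$.

The maximal invariant set in $\bigcup_iB\times J_i$ is $\Lambda\times K$, and it lies in the interior of this union. It is hyperbolic with splitting $\mathbb R^d\oplus\mathbb R$, and $G$ acts on it as the two-sided full shift. ∎

Part (a) proves (2) and (3). Part (b), used inside a chart, proves (4) and (5). Indeed $N_\delta(K)\asymp\delta^{-\log M/\log L}$, so taking the product with $K$ adds the same number to both box dimensions. A local stable slice lies in $\Lambda\times\{t\}$ and contains some $S_w(\Lambda)\times\{t\}$, so it has the same box dimensions as $\Lambda$. This proves Theorem B. ∎

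## 5. Proof of Theorem C(a)

Let $\alpha_1(A)\ge\alpha_2(A)$ be the singular values of a matrix $A$. For $\alpha\ge\beta>0$ put

$$\phi^s(\alpha,\beta)=\begin{cases}\alpha^s,&0\le s\le1,\\ \alpha\beta^{s-1},&s\ge1,\end{cases}\qquad\phi^s(A)=\phi^s(\alpha_1(A),\alpha_2(A)).$$

The *affinity dimension* of a system is the zero of the decreasing function $s\mapsto\lim_n\frac1n\log\sum_{|w|=n}\phi^s(A_w)$. Only its minimum with 2 will matter.

Fix a left-invariant Riemannian metric on the affine group. A system is *exponentially separated* if there is $c>0$ such that, for every $n$, distinct words of length $n$ give maps at distance greater than $c^n$.

**Theorem (Hochman–Rapaport [HR, Theorem 1.1]).** Suppose a finite system of invertible affine contractions of the plane is strongly irreducible and exponentially separated, has no common fixed point, and does not consist of similarities in any coordinates. Then the Hausdorff dimension of its attractor is the minimum of 2 and its affinity dimension.

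Passing to cone-preserving subsystems, as we do below, is an idea from [MS]. Step 1 is a simple case of an argument in [AMS].

Let $s=\dim_HF$. We may assume that $s<2$ and that $F$ is not a point, so that $F$ is infinite. By [F89] we may assume that the maps are not all similarities in any coordinates. We shall prove that

$$N_\delta(F)\le C\delta^{-s}\log(1/\delta), \tag{7}$$

which implies Theorem C(a). Let $\Gamma$ be the semigroup generated by the system, and write $A_g$ for the linear part of $g\in\Gamma$.

**Step 1: good maps.** The matrices $A_g/|\det A_g|^{1/2}$ are unbounded. Otherwise their closure would be a compact group, which preserves an inner product. So some rank one matrix $X$ is a limit of scalar multiples of the $A_g$. By irreducibility, $\operatorname{tr}(A_hX)\ne0$ for some $h\in\Gamma$. Thus a rank one projection $\Pi$ is a limit of scalar multiples of matrices $A_{P_n}$ with $P_n\in\Gamma$. Choose coordinates in which $\Pi=\operatorname{diag}(1,0)$.

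Call an invertible matrix *good* if its upper left entry is, in modulus, more than ten times each other entry. Call $g\in\Gamma$ good if $A_g$ is good. Let $I$ be the set of lines through 0 with slope in $[-1,1]$.

A direct calculation with slopes shows that a good matrix $A$ contracts $I$ into its interior, with $\operatorname{diam}A(I)\le C\alpha_2(A)/\alpha_1(A)$. So $A$ has an attracting eigenline in $I$ and a repelling eigenline outside $I$. For vectors $v$ with direction in $I$, we have $|(Av)_1|\ge\frac12\|A\||v_1|$. Since $\phi^s(A)$ equals $\|A\|^s$ or $\|A\|^{2-s}|\det A|^{s-1}$, good matrices satisfy

$$\phi^s(A_1\cdots A_n)\ge2^{-n}\phi^s(A_1)\cdots\phi^s(A_n). \tag{8}$$

We claim that there are finitely many pairs $(g_j,h_j)\in\Gamma^2$ such that

$$\text{for every }g\in\Gamma,\text{ some }g_j\,g\,h_j\text{ is good.} \tag{9}$$

Let $A$ be any matrix of norm one. Irreducibility gives $g',h'\in\Gamma$ with $\Pi A_{g'}AA_{h'}\Pi\ne0$. For large $n$, the entries of $A_{P_ng'}AA_{h'P_n}$ satisfy the inequalities that define goodness. These persist in a neighbourhood of $A$, so compactness gives (9).

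**Step 2: the good maps have no common fixed point and no common eigenline.** Suppose they all fix a point $z$. By (9), each $g\in\Gamma$ satisfies $g(h_jz)=g_j^{-1}z$ for some $j$. Taking longer and longer words shows that $F$ lies in the finite set $\{g_j^{-1}z\}_j$, a contradiction.

Suppose their linear parts all fix a line $l$. Then the matrices $A_g$ lie in the union of the finitely many linear spaces $\{A: AA_{h_j}l\subset A_{g_j}^{-1}l\}$. So does their Zariski closure in $GL_2(\mathbb R)$, which is a group. Its Zariski identity component is an irreducible variety, so it lies in one of these spaces. As it contains the identity, it fixes a line. That line has a finite orbit, contradicting strong irreducibility.

**Step 3: separated families of good maps are small.** For good $g$, let $\xi(g)\in\mathbb R^2\times I$ consist of its fixed point and its attracting line. By Step 2, neither $\xi$ nor the repelling line is constant on the good maps. So there are good maps $G_1,G_2$ for which both differ. If $\xi(G_1)$ and $\xi(G_2)$ agree in one of their two components, add a good map $G_3$ that differs from them in that component. The two or three maps $G_i$ have distinct values of $\xi$, no common fixed point and no common eigenline.

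Let $B$ be a large closed ball in the original metric that is mapped into itself by $\Gamma$ and contains all the sets $h_j^{-1}F$. Affine maps act on pairs (point, direction), and good maps send $Z=B\times I$ into itself. The sets $G_i^k(Z)$ shrink to $\xi(G_i)$ as $k\to\infty$. Fix $k$ so that the maps $H_i=G_i^k$ have pairwise disjoint images of $Z$.

Let $W$ be any finite set of good maps for which the sets $g(Z)$, $g\in W$, are pairwise disjoint. The maps of the system

$$\{H_i^2\}_i\ \cup\ \{H_1H_2\,g: g\in W\}$$

send $Z$ to pairwise disjoint subsets of $Z$. We check the hypotheses of the Hochman–Rapaport theorem for this system.

If $u,v$ are compositions given by distinct words of the same length, then $u^{-1}v(Z)\cap Z=\emptyset$. Since $Z$ has interior, $u^{-1}v$ lies outside a fixed neighbourhood of the identity. This gives exponential separation. The maps $H_i^2$ have no common fixed point. Each has eigenvalues of distinct moduli, so it is not a similarity in any coordinates, and its only periodic lines are its two eigenlines. As there is no common eigenline, the system is strongly irreducible.

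The attractor of this system lies in $F$, so its affinity dimension is at most $s$. By (8),

$$\sum_{g\in W}\phi^s(A_g)\le C, \tag{10}$$

with $C$ independent of $W$.

**Step 4: covering.** For dyadic numbers $\rho\ge\sigma$, let $\mathcal G(\rho,\sigma)$ be the set of good maps with $\alpha_1\in(\rho/2,\rho]$ and $\alpha_2\in(\sigma/2,\sigma]$.

Let $g\in\mathcal G(\rho,\sigma)$ and $(z,l)\in g(Z)$. The line $l$ is spanned by a vector $A_gv$ with $|v|=1$ and $|A_gv|\ge\rho/C$, and $|\det A_g|\le\rho\sigma$. So $g(B)$ lies in the $C\rho\times C\sigma$ rectangle centred at $z$ with long side parallel to $l$. Since $\operatorname{diam}A_g(I)\le C\sigma/\rho$, all these rectangles for a fixed $g$ lie in a single $C\rho\times C\sigma$ rectangle, with a larger constant. That rectangle contains $g'(B)$ for every $g'\in\mathcal G(\rho,\sigma)$ with $g'(Z)\cap g(Z)\neq\emptyset$.

Take a maximal $W\subset\mathcal G(\rho,\sigma)$ with disjoint images of $Z$. By (10), the set $\bigcup_{g\in\mathcal G(\rho,\sigma)}g(B)$ is covered by at most $C/\phi^s(\rho,\sigma)$ rectangles of size $C\rho\times C\sigma$.

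Now stop each infinite word at the first time that $\alpha_1\le\delta$ if $s\le1$, or that $\alpha_2\le\delta$ if $s>1$. The resulting sets $g(F)$ cover $F$. By (9), each lies in some $g_j^{-1}(\tilde g(B))$, where $\tilde g=g_jgh_j$ is good and has singular values comparable to those of $g$. Only $O(\log(1/\delta))$ classes $\mathcal G(\rho,\sigma)$ occur.

If $s\le1$, then $\rho\asymp\delta$, and each class needs at most $C\delta^{-s}$ sets of diameter $\delta$. If $s>1$, then $\sigma\asymp\delta$, and each class needs at most $C\rho^{-1}\delta^{1-s}\cdot\rho/\delta=C\delta^{-s}$ such sets. This proves (7). ∎

## 6. Proof of Theorem C(b)

We use the following special case of [BHR, Proposition 6.6].

**Theorem (Bárány–Hochman–Rapaport).** Suppose a strongly separated planar system has $M$ maps, with lower triangular linear parts that are not simultaneously diagonalizable. Suppose they all have diagonal $(a,c)$, where $0<a<c<1$. Then the Hausdorff dimension $t$ of the attractor satisfies $M\phi^t(c,a)=1$.

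Let $F$ be strongly separated, and put $s=\underline{\dim}_BF$ and $\bar s=\overline{\dim}_BF$. By part (a), we may assume that the linear parts preserve a finite set of lines. If there are at least three lines, the normalized matrices generate a finite group. The maps are then similarities in suitable coordinates, and [F89] applies. After a change of coordinates, two cases remain.

- **Case I.** Every linear part is diagonal or antidiagonal.
- **Case II.** The linear parts are lower triangular and not simultaneously diagonalizable.

Let $K_1,K_2$ be the coordinate projections of $F$. In both cases, each ball of small radius $\rho$ centred on $K_1$ contains a subset of $K_1$ that is similar to $K_1$ with ratio comparable to $\rho$. By Falconer's implicit theorem [F89], such a set has a box dimension, which we call $\gamma_1$. In Case I the same holds for $K_2$, with dimension $\gamma_2$. If some matrix is antidiagonal, then $\gamma_1=\gamma_2$.

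When $A_w$ is lower triangular, write $a_w$ and $c_w$ for the moduli of its first and second diagonal entries, and $b_w$ for the modulus of its lower left entry. For a product of $n$ lower triangular matrices from a fixed finite set,

$$b_w\le Cn\,a_w\max_{0\le j\le n}r_j,\qquad r_j=\frac{c_{w_1\cdots w_j}}{a_{w_1\cdots w_j}}. \tag{11}$$

**Lemma 6.1.** Let $W$ be a set of words of equal length whose matrices are lower triangular, with $a_w=a$ and $c_w=c$ for all $w\in W$.

(i) If $a\ge c$, then $\#W\,(a/c)^{\gamma_1}\le c^{-s}$.

(ii) If $a<c$ and we are in Case II, then $\#W\,\phi^s(c,a)\le1$.

*Proof.* (i) For $w\in W^k$, (11) gives $\alpha_2(A_w)\ge c^k/(Ck)$, where $C$ depends on $W$. By strong separation, the sets $S_wF$ with $w\in W^k$ are more than $\delta_k=c^k/(C'k)$ apart, for some $C'\ge1$. Each projects onto a copy of $K_1$ scaled by $a^k$. Therefore

$$N_{\delta_k}(F)\ge(\#W)^k\,N_{(c/a)^k}(K_1).$$

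Since $\log\delta_{k+1}/\log\delta_k\to1$, the lower box dimension can be computed along the scales $\delta_k$. This gives (i).

(ii) Let $k$ be large. Choose $W_k\subset W^k$, containing at least a quarter of the words, on which the signs of the diagonal entries are constant. Fix $u\in W_k$ and let $l$ be the non-vertical eigenline of $A_u$. By the hypothesis of Case II, some letter $i$ has $A_il\ne l$. Put

$$W'=\{wi:w\in W_k\}\cup\{iu\}.$$

These words have a common length and a common diagonal, and $a^ka_i<c^kc_i$ because $k$ is large.

The matrices $A_{ui}$ and $A_{iu}=A_iA_{ui}A_i^{-1}$ have different non-vertical eigenlines. Indeed, a common one would be fixed by $A_i$, hence by $A_u$, and so would equal $l$.

The subsystem $(W')^2$ has positive diagonal entries and satisfies the hypotheses of the theorem above. Its attractor lies in $F$, so it has Hausdorff dimension at most $s$. Hence

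$$\tfrac14(\#W)^k\,\phi^s(c^kc_i,\,a^ka_i)\le1 .$$

Take $k$-th roots and let $k\to\infty$. ∎

Write $X\lessapprox Y$ for $X\le\delta^{-o(1)}Y$ as $\delta\to0$.

**Case I.** Stop each infinite word when first $\alpha_2(A_w)\le\delta$. The set $S_wF$ lies in a $C\alpha_1\times C\alpha_2$ rectangle. Its projection to the long side is a copy of some $K_i$ scaled by $\alpha_1$. So

$$N_\delta(S_wF)\lessapprox(\alpha_1/\alpha_2)^{\gamma_i}.$$

Classify the stopped words by their length and the moduli of their four matrix entries. The nonzero moduli are monomials of degree $O(\log(1/\delta))$ in finitely many numbers, so there are $\lessapprox1$ classes.

For a class of diagonal matrices, apply Lemma 6.1(i), exchanging the coordinates if necessary. It shows that the class contributes $\lessapprox\delta^{-s}$. For a class of antidiagonal matrices, append a fixed antidiagonal letter before applying the lemma. This changes the singular values by bounded factors, and $\gamma_1=\gamma_2$, so the same bound holds. Thus $\bar s\le s$.

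**Case II.** Fix $t>\bar s$ and $\varepsilon>0$. Call a word of length $n\ge1$ *steep* if $r_n>r_j$ for all $0\le j<n$. Stop each infinite word at its first prefix $w$ such that either

- $w$ is steep and $|w|\ge\varepsilon\log(1/\delta)$, or
- $\min(a_w,c_w)\le\delta$.

A stopped word has length $n\le C\log(1/\delta)$ and satisfies $\min(a_w,c_w)\ge\delta/C$. Its steep proper prefixes have length less than $\varepsilon\log(1/\delta)$. Therefore

$$\max_{j\le n}r_j\le C\delta^{-C_0\varepsilon}, \tag{12}$$

where $C_0$ depends only on the system.

Classify the stopped words by the rule that stopped them and by the number of occurrences of each letter. There are $\lessapprox1$ classes. On a class $W$, the values $a=a_w$ and $c=c_w$ are constant. There are three possibilities.

*First rule.* Here $a<c$, and $b_w\le Cnc$ by (11). So $S_w$ maps a set of diameter $\rho$ into an $a\rho\times Cnc\rho$ rectangle. Cover $F$ by $C\rho^{-t}$ sets of diameter $\rho$, where $\rho=\delta/c$ if $t\le1$ and $\rho=\delta/a$ if $t>1$. This gives

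$$N_\delta(S_wF)\lessapprox\phi^t(c,a)\,\delta^{-t}\le c^{\,t-s}\phi^s(c,a)\,\delta^{-t}.$$

We have $c\le\delta^{\nu\varepsilon}$, where $\nu=-\log\max_ic_i>0$. By Lemma 6.1(ii), the class contributes $\lessapprox\delta^{-t+\nu\varepsilon(t-s)}$.

*Second rule, with $a\ge c$.* Here $c\asymp\delta$. Cover $K_1$ by $\lessapprox(a/c)^{\gamma_1}$ intervals of length $c/a$. By (11) and (12), $S_w$ maps the part of $F$ above each interval to a set of diameter $\lessapprox\delta^{1-C_0\varepsilon}$. By Lemma 6.1(i), the class contributes $\lessapprox\delta^{-s-2C_0\varepsilon}$.

*Second rule, with $a<c$.* Here $a\asymp\delta$, and $S_wF$ has diameter $\lessapprox\delta^{1-C_0\varepsilon}$ by (11) and (12). Lemma 6.1(ii) gives $\#W\le1/\phi^s(c,a)\le a^{-s}$. The class again contributes $\lessapprox\delta^{-s-2C_0\varepsilon}$.

Summing over the classes and letting $t\downarrow\bar s$, we obtain

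$$\bar s\le\max\{\bar s-\nu\varepsilon(\bar s-s),\ \ s+2C_0\varepsilon\}.$$

If $\bar s>s$, both terms on the right are less than $\bar s$ for small $\varepsilon$, which is impossible. Hence $\bar s=s$. ∎

## 7. What remains open

The construction in Section 3 needs finite smoothness, and its gap shrinks as $r\to\infty$. We do not know whether a $C^\infty$ surface repeller can fail to have a box dimension. The matrices in Theorem A have exactly one common eigenline. We do not know whether there is an overlapping planar counterexample whose matrices are all diagonal or antidiagonal.
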